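\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{maintheorem}{Theorem}
\newtheorem*{conjecture}{Conjecture}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathcal T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\M}{\mathcal M}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Cc}{\mathcal C}
\newcommand{\GL}{\mathrm{GL}^+(2,\R)}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Holomorphic retractions onto Teichm\"uller disks]{Holomorphic retractions onto Teichm\"uller disks and zeros of odd order}
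\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gekhtman and Markovic conjectured that a Teichm\"uller disk is a holomorphic retract of Teichm\"uller space exactly when its quadratic differential has no unmarked zero of odd order. We prove this for spheres with any number of marked points. On closed surfaces of any genus, we prove it for every differential that is not pulled back from the sphere by a map of degree at least three. The proofs combine the theorem of Eskin-Mirzakhani-Mohammadi with a monodromy obstruction that appears when two singularities of odd order collide. For closed surfaces we also use results of Apisa-Wright and Lanneau.
\end{abstract}
\maketitle

\section{Introduction}
A Teichm\"uller disk is a copy of the upper half-plane $\HH$ in Teichm\"uller space, obtained by affinely deforming the flat metric of a quadratic differential. It is natural to ask which of these disks are holomorphic retracts. The question is central to the complex geometry of Teichm\"uller space. By Royden \cite{Roy}, the Teichm\"uller metric is the Kobayashi metric, so a disk is a retract precisely when the Carath\'eodory and Teichm\"uller metrics agree on it.

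We write $\T=\T_{g,n}$ for the Teichm\"uller space of genus $g$ surfaces with $n$ marked points, and $\tau^\phi:\HH\to\T$ for the disk of a quadratic differential $\phi$. We call $\phi$ \emph{retracting} if there is a holomorphic map $F:\T\to\HH$ with $F\circ\tau^\phi=\mathrm{id}$.

Kra \cite{Kra} proved that $\phi$ is retracting when all its unmarked zeros have even order (see also \cite{McM,GM}). Markovic \cite{Mar} found the first differentials that are not retracting, and deduced that the two metrics differ on $\T_{g,0}$ for $g\geq2$. Gekhtman-Markovic \cite{GM} then proposed

\begin{conjecture}
A nonzero quadratic differential is retracting if and only if all its unmarked zeros have even order.
\end{conjecture}

They proved it for $\T_{0,5}\simeq\T_{1,2}$, and Lin-Su \cite{LS} proved it for $\T_{0,6}\simeq\T_{2,0}$. To our knowledge, it has not been established for any Teichm\"uller space of dimension greater than three. Our first result settles it in genus zero.

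\begin{maintheorem}\label{thm:sphere}
The conjecture holds in $\T_{0,n}$ for every $n\geq4$.
\end{maintheorem}

For closed surfaces, we obtain

\begin{maintheorem}\label{thm:closed}
Let $g\geq2$ and $n=0$.
\begin{enumerate}[(i)]
\item The conjecture holds for every differential that is not pulled back from $\mathbb{CP}^1$ by a holomorphic map of degree at least three.
\item In any stratum with a zero of odd order, the retracting differentials lie in finitely many affine invariant submanifolds of positive codimension.
\end{enumerate}
\end{maintheorem}

Both theorems come from a criterion valid for all $g$ and $n$. Call a cylinder \emph{odd} if one of its boundary components is a single closed saddle connection based at an unmarked zero $x_1$ of odd order, and the other is either
\begin{itemize}
\item a single closed saddle connection based at a singularity $x_2\neq x_1$ of odd order, or
\item a saddle connection joining two simple poles, traversed back and forth.
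\end{itemize}

\begin{maintheorem}\label{thm:odd}
A quadratic differential that has an odd cylinder is not retracting.
\end{maintheorem}

\begin{remark}
We do not prove the conjecture in full. In positive genus with marked points, we only prove Theorem~\ref{thm:odd}. For closed surfaces, the case left open consists of certain loci of covers of the sphere, of the kind studied in \cite{AW2}. An example is the pull-back of $dx^2/(x(x-1)(x-t))$ to the curve $y^5=x(x-1)(x-t)$. It has four zeros of order three and a single cylinder in each periodic direction, and our method does not apply to it.
\end{remark}

\subsection*{Outline}
We follow the strategy that Nguyen-Pan-Su \cite{NPS} used for closed geodesics through a marked point. The surfaces with an exceptional property form a closed $\GL$-invariant set, which by \cite{EMM} is a finite union of affine invariant submanifolds. Since cylinders persist under deformation, one well-chosen cylinder on one surface rules out a whole submanifold.

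\begin{enumerate}
\item In Section~\ref{sec:locus} we consider a maximal submanifold $\M$ of retracting differentials, and show that every cylinder can be deformed on its own within $\M$. This step rests on the work of Gekhtman-Markovic \cite{GM}. Its connection with the classification of orbit closures was pointed out by Apisa-Wright \cite{AW2}.

\medskip
\item The main new step is Theorem~\ref{thm:odd}. Collapsing an odd cylinder produces a path in $\T$ that converges to an interior point, and along which a retraction $F$ is extremal for the Schwarz lemma. The maximum principle spreads this extremality over an analytic set through the limit point. This is incompatible with the monodromy of the periods around the collision of $x_1$ and $x_2$. Markovic \cite{Mar} analysed such a collapse in $\T_{0,5}$ by Schwarz-Christoffel asymptotics. There the cylinder deformations fill an open subset of $\T$, which our argument does not require.

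\medskip
\item For Theorem~\ref{thm:sphere}, we show directly that $\M$ is a whole stratum, and we exhibit an odd cylinder in that stratum.

\medskip
\item For Theorem~\ref{thm:closed}, the results of \cite{AW2} show that $\M$ is a component of a stratum or consists of covers of the sphere. We find an odd cylinder in each non-hyperelliptic component by splitting a zero.
\end{enumerate}

\section{Background}\label{sec:background}

\subsection{Teichm\"uller disks}
The cotangent space at $X\in\T$ is the space of quadratic differentials with at most simple poles, located at the marked points. It pairs with Beltrami differentials by $\int q\mu$, and the norm $\|q\|=\int|q|$ is the flat area. If $\phi=dz^2$ in flat charts $z=x+iy$, then $\tau^\phi(\lambda)$ is the surface with charts $x+\lambda y$. Thus $\tau^\phi(i)=X$, and the derivative of $\tau^\phi$ at $i$ is $\frac i2\bar\phi/|\phi|$.

For a holomorphic map $F:\T\to\HH$, we put $q_F=\frac i2\,dF$. Then $q_F(Y)$ is a quadratic differential on $Y$ that depends holomorphically on $Y$.

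\begin{lemma}\label{lm:schwarz}
We have $\|q_F(Y)\|\leq\Im F(Y)$ for all $Y\in\T$. If $F\circ\tau^\phi(\lambda)=\|\phi\|\lambda+b$ with $b\in\R$, then $q_F(X)=\phi$.
\end{lemma}
\begin{proof}
If $\|\mu\|_\infty=1$, the Schwarz lemma applied to the disk $\{t\mu:|t|<1\}$ gives $|dF(\mu)|\leq2\Im F(Y)$. This is the first assertion. In the second,
$$\int q_F(X)\,\frac{\bar\phi}{|\phi|}=\|\phi\|=\Im F(X)\geq\|q_F(X)\|.$$
Hence the meromorphic function $q_F(X)/\phi$ is nonnegative, so it is constant, and the constant is $1$.
\end{proof}

\subsection{Strata and cylinders}
The \emph{singularities} of $\phi$ are its zeros and the marked points. A \emph{stratum} $\Q$ is obtained by prescribing the orders at the marked points and at the unmarked zeros. On the holonomy double cover $\hat X$, which is branched at the singularities of odd order, $\phi$ becomes the square of a holomorphic one-form $\omega$. The anti-invariant relative periods of $\omega$ are local coordinates on $\Q$.

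Cylinders are open, maximal, and contain no singularity. To \emph{deform} a horizontal cylinder $C$ of height $h$ by $\lambda\in\HH$ is to replace $x+iy$ by $x+\lambda y$ on $C$ only. This adds $(\lambda-i)h\,\eta_C$ to the periods, where $\eta_C$ is the integral class that counts signed crossings of the preimage of $C$. When $\Im\lambda=1$ we speak of a \emph{twist}. Cylinders in other directions are deformed after a rotation. A differential is \emph{horizontally periodic} if the closures of its horizontal cylinders cover the surface. This is the case when all its periods have rational imaginary part.

A \emph{one-cylinder differential} is a horizontal cylinder whose boundary circles are cut into intervals glued in pairs. Each pair forms an \emph{edge}. We call it a \emph{top}, \emph{bottom} or \emph{mixed} edge according as its two copies are both on the top circle, both on the bottom circle, or one on each. The edge lengths are arbitrary positive numbers, provided the top edges and the bottom edges have the same total length. Together with the twist, they give the real parts of the period coordinates.

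\subsection{Affine invariant submanifolds}
These are the closed connected immersed submanifolds of a stratum that are locally defined by real linear equations in period coordinates. Near any point, such a submanifold is a finite union of linear subspaces, which we call its \emph{branches}. The results below apply to quadratic differentials through the double cover.

\begin{theorem}[\cite{EMM}]\label{thm:EMM}
A closed $\GL$-invariant subset of a stratum is the union of finitely many affine invariant submanifolds.
\end{theorem}

\begin{theorem}[\cite{SW}]\label{thm:SW}
Let $u_t=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$. The closure of $\{u_t\phi:t\in\R\}$ in the stratum of $\phi$ contains a horizontally periodic differential.
\end{theorem}

\begin{theorem}[\cite{Wr1}]\label{thm:field}
If a tangent space of an affine invariant submanifold contains an integral class that is nonzero in absolute cohomology, then the submanifold is locally defined by rational equations.
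\end{theorem}

The last statement holds because the Galois conjugates of the absolute part of the tangent space are linearly independent \cite{Wr1}.

We say that \emph{all cylinders are free} in $\M$ if, for every cylinder $C$ of every $\phi\in\M$, the class $\eta_C$ is tangent to every branch of $\M$ at $\phi$. In that case all deformations of $C$ stay in $\M$.

\subsection{Geminal submanifolds and covers}\label{sec:geminal}
This subsection and the next are needed only for Theorem~\ref{thm:closed}. An affine invariant submanifold $\mathcal N$ of translation surfaces is \emph{geminal} if every cylinder on every surface of $\mathcal N$ can be deformed within $\mathcal N$, either alone or equally with a \emph{twin}. A twin is a second cylinder that is parallel and isometric to the first on all nearby surfaces of $\mathcal N$.

\begin{theorem}[\cite{AW2}]\label{thm:AW}
A geminal submanifold is one of the following:
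\begin{enumerate}[(a)]
\item a component of a stratum of abelian differentials, or a full locus of degree two translation covers of such a component;
\item the locus of holonomy double covers of a component of a stratum of quadratic differentials;
\item a full locus of translation covers of a locus as in (b), where the stratum has genus zero.
\end{enumerate}
\end{theorem}

We also use two facts about branched covers that respect the flat structure up to sign (see \cite{Mol,La1,AW1}). First, a translation surface that is not a torus cover has a unique \emph{minimal half-translation quotient}, which is covered by all its other quotients. Second, consider a component of a stratum of positive genus that is not hyperelliptic and does not consist of torus covers. A surface with dense orbit in it is not a cover of degree greater than one.

\subsection{Adjacency of strata}
In a hyperelliptic component, every differential is pulled back from the sphere by a map of degree two. For the other components, we have

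\begin{theorem}[{\cite[\S5]{La2}}]\label{thm:Lanneau}
Let $g\geq3$, and let $\Cc$ be a non-hyperelliptic component of a stratum $\Q$ of holomorphic quadratic differentials that are not squares. Then the closure of $\Cc$ contains a component $\Cc_0$ of the stratum $\Q(4g-4)$ of non-square differentials with one zero. Moreover, every differential of $\Q$ close enough to a given point of $\Cc_0$ lies in $\Cc$.
\end{theorem}

The last sentence expresses that the ways of splitting a zero into zeros of given orders form a connected set (see \cite{HM,La2}). For the list of components, see \cite{La2,CM}.

\section{The locus of retracting differentials}\label{sec:locus}
Let $\Rc$ be the set of retracting differentials. The next three statements are due to Gekhtman \cite{Gek} and Gekhtman-Markovic \cite{GM}. We give short proofs, since we need to keep track of the derivative of the retraction.

\begin{lemma}\label{lm:closed}
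The set $\Rc$ is closed among nonzero differentials, and is invariant under $\GL$ and the mapping class group.
\end{lemma}
\begin{proof}
The action of $\GL$ only reparametrizes the disk, and mapping classes act biholomorphically. Suppose $\phi_m\to\phi$, with retractions $F_m$. Each $F_m$ takes the value $i$ at the base point of $\phi_m$, so a subsequence converges. Its limit is a retraction for $\phi$.
\end{proof}

Let $\phi$ be horizontally periodic, with cylinders $C_1,\dots,C_k$ of areas $A_1,\dots,A_k$. For $\lambda\in\HH^k$, let $\phi_\lambda$ be obtained by deforming each $C_j$ by $\lambda_j$, and let $E(\lambda)\in\T$ be the underlying surface. The map $E$ is holomorphic. We write $L(\lambda)=\sum A_j\lambda_j$ and $\one=(1,\dots,1)$.

\begin{proposition}\label{prop:GM}
If $\phi\in\Rc$, then there is a holomorphic map $F:\T\to\HH$ with $F\circ E=L$.
\end{proposition}
\begin{proof}
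We may assume $\|\phi\|=1$. Let $G$ be a retraction for $\phi$, and put $f=G\circ E$, so that $f(\zeta\one)=\zeta$. Lemma~\ref{lm:schwarz} gives $q_G(E(\zeta\one))=\phi_{\zeta\one}$. It follows that $\partial f/\partial\lambda_j=A_j$ along the diagonal.

The maps $\lambda\mapsto f(y\lambda)/y$, for $y>0$, form a normal family, so their second derivatives near $i\one$ are uniformly bounded. Therefore, for fixed $x\in\R^k$,
$$f(x+iy\one)=iy+L(x)+O(1/y)\qquad\text{as }y\to\infty.$$
By the Nevanlinna representation of self-maps of $\HH$, this means that
$$f(x+\zeta\one)=\zeta+L(x)+\int_\R\frac{d\nu_x(s)}{s-\zeta}$$
for a finite positive measure $\nu_x$. Taking $\zeta=t+i$, we see that $f(\lambda+t\one)-t\to L(\lambda)$ as $t\to+\infty$, for every $\lambda\in\R^k+i\one$. These maps form a normal family, and $\R^k+i\one$ is a set of uniqueness. So the convergence is locally uniform on $\HH^k$.

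Let $\mu_j$ be the modulus of $C_j$. Choose $t_m\to+\infty$ such that $t_m\mu_j\to0$ in $\R/\Z$ for all $j$. A Dehn twist about $C_j$ translates $\lambda_j$ by $1/\mu_j$. Hence there are mapping classes $D_m$ with $D_m\circ E(\lambda)=E(\lambda+t_m\one+o(1))$. Any subsequential limit $F$ of $G\circ D_m-t_m$ satisfies $F\circ E=L$.
\end{proof}

\begin{corollary}\label{cor:GM}
In this situation, $\phi_\lambda\in\Rc$ and $q_F(E(\lambda))=\phi_\lambda$ for all $\lambda\in\HH^k$.
\end{corollary}
\begin{proof}
The disk of $\phi_\lambda$ is $\zeta\mapsto E(\Re\lambda+\zeta\Im\lambda)$. On it, $F$ equals $L(\Re\lambda)+\|\phi_\lambda\|\zeta$. Now apply Lemma~\ref{lm:schwarz}.
\end{proof}

By Lemma~\ref{lm:closed} and Theorem~\ref{thm:EMM}, the intersection of $\Rc$ with a stratum $\Q$ is a finite union of affine invariant submanifolds, none contained in another. We call them the \emph{pieces} of $\Rc$. The proof of the next proposition is modelled on that of Wright's cylinder deformation theorem \cite{Wr2}.

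\begin{proposition}\label{prop:free}
All cylinders are free in every piece $\M$ of $\Rc$.
\end{proposition}
\begin{proof}
Call a point of $\Rc\cap\Q$ \emph{plain} if it lies on only one branch of only one piece. Plainness is $\GL$-invariant. In each branch, the points that are not plain lie locally in finitely many proper complex subspaces.

Let $C$ be a cylinder of $\phi\in\M$, and let $V$ be a branch at $\phi$. Since $C$ persists under small deformations, we may move $\phi$ within $V$ and assume it is plain. We may also assume that $C$ is horizontal. By Theorem~\ref{thm:SW}, a sequence $u_{t_m}\phi$ converges to a horizontally periodic $\psi\in\M$. Along a subsequence, the $u_{t_m}\phi$ lie in one branch $V'$ at $\psi$. The cylinders $u_{t_m}C$ have fixed height and circumference, so we may also assume that they converge to a horizontal cylinder $C'$ of $\psi$.

Small real deformations of $\psi$ in $V'$ remain horizontally periodic, and they are not contained in finitely many proper complex subspaces. So one of them is plain. By Corollary~\ref{cor:GM}, small twists of $C'$ on this surface stay in $\Rc$, hence in $V'$. Thus $\eta_{C'}$ is tangent to $V'$. For large $m$ this class is the class of $u_{t_m}C$. Applying $u_{-t_m}$, we conclude that $\eta_C$ is tangent to $V$.
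\end{proof}

\begin{lemma}\label{lm:onecyl}
If all cylinders are free in $\M$, then $\M$ contains a one-cylinder differential.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:SW}, $\M$ contains a horizontally periodic differential. Suppose it has at least two horizontal cylinders, and let $C$ be one of them. For all but countably many twists of $C$, the closure of $C$ contains no vertical saddle connection. Make such a twist, and let the height of $C$ tend to zero. No saddle connection shrinks to a point, so the limit lies in the stratum, hence in $\M$. It is horizontally periodic with one cylinder fewer, and we conclude by induction.
\end{proof}

\section{Proof of Theorem~\ref{thm:odd}}\label{sec:odd}
Suppose that $\phi\in\Rc$ has an odd cylinder $C$. We take $C$ horizontal, with $x_1$ on its top boundary. If the bottom boundary joins two poles, we let $x_2$ be one of them.

\subsection{Collapsing the cylinder}
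Let $\M$ be a piece containing $\phi$. By Proposition~\ref{prop:free}, the class $\eta_C$ is tangent to $\M$. It is nonzero in absolute cohomology, being dual to a cycle with nonzero period. So $\M$ is defined by rational equations, by Theorem~\ref{thm:field}. Odd cylinders persist under small deformations. We can therefore perturb $\phi$ in $\M$, keeping $C$ horizontal, so that all periods have rational imaginary part. Then $\phi$ is horizontally periodic.

Next we deform $C$ so that it has height one and is crossed by a vertical saddle connection $\sigma$ from $x_2$ to $x_1$. Let $c$ be its circumference. The cylinder $C$ occupies an angle of only $\pi$ at $x_1$, so it is not the only horizontal cylinder.

In this section $\lambda$ is a single variable, and $(Y_\lambda,\phi_\lambda)$ is obtained by deforming only $C$. Proposition~\ref{prop:GM} and Corollary~\ref{cor:GM} give a holomorphic map $F:\T\to\HH$ and a constant $F_0\in\HH$ such that
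\begin{equation}\label{eq:contact}
F(Y_\lambda)=F_0+c\lambda,\qquad q_F(Y_\lambda)=\phi_\lambda,\qquad\|\phi_\lambda\|=\Im(F_0+c\lambda).
\end{equation}

Delete $C$ and glue its boundary components along vertical segments. These components are disjoint, so the result is a half-translation surface $(Y_0,\phi_0)$ of the same genus. The points $x_1$ and $x_2$ become one point $p$, and the other singularities remain distinct and keep their orders. Since $x_1$ is unmarked, $Y_0$ is a point of $\T$.

\begin{claim}
As $y\to0^+$, we have $Y_{iy}\to Y_0$ in $\T$ and $\sigma$ shrinks to $p$. Moreover $q_F(Y_0)=\phi_0$.
\end{claim}
\begin{proof}[Proof of the claim]
On $Y_{iy}$, let $S$ be the strip of height $\sqrt y$ along the outer side of the top boundary of $C$. Compress $C\cup S$ vertically onto $S$, and use the identity elsewhere. This maps the complement of a disc of diameter $O(\sqrt y)$ around $\sigma$ onto the complement of a similar disc around $p$, with dilatation tending to $1$.

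Each of the two discs contains at most one marked point, and is surrounded by an annulus whose modulus tends to infinity. In uniformizing coordinates on larger discs, the map is therefore asymptotic to a rotation on compact subsets of the punctured disc. So it can be modified near $\sigma$ to a homeomorphism that respects the marked points and has dilatation tending to $1$. This gives $Y_{iy}\to Y_0$. The flat structures converge on compact subsets of $Y_0\setminus\{p\}$, so \eqref{eq:contact} gives $q_F(Y_0)=\phi_0$.
\end{proof}

\subsection{An analytic set}
Let $B$ be a small ball around $Y_0$ in $\T$. Around each singularity of $\phi_0$, choose a coordinate disc on the fibres of the universal curve over $B$, depending holomorphically on the fibre. We arrange that marked points are at the origin. After shrinking $B$, all singularities of $q_F(Y)$ with $Y\in B$ lie well inside these discs.

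Let $x_1,\dots,x_r$ be the singularities of $\phi$, with orders $m_1,\dots,m_r$. Let $\Omega$ be the space of pairs $(Y,\xi)$, where $Y\in B$ and $\xi_j$ is a point of the disc corresponding to $x_j$, with $\xi_j=0$ when $x_j$ is marked. The points $\xi_1$ and $\xi_2$ lie in the same disc, the one around $p$. Put
$$\delta=\xi_1-\xi_2,\qquad\Omega^*=\Omega\setminus\{\delta=0\},\qquad o=(Y_0,0).$$
The set
$$Z=\Big\{(Y,\xi)\in\Omega:\ \operatorname{div}q_F(Y)=\sum m_j\xi_j\Big\}$$
is analytic, by the Weierstrass preparation theorem. By the claim, the differentials $\phi_{iy}$ define points $w_y\in Z\cap\Omega^*$ that tend to $o$.

Outside the discs, $\omega=\sqrt{q_F(Y)}$ defines a double cover of $Y$ for every $Y\in B$. Extend it across the discs, with branch points at the $\xi_j$ for which $m_j$ is odd. This gives a locally trivial family of closed surfaces $\hat Y$ over $\Omega^*$. Over $Z\cap\Omega^*$, these are the holonomy double covers of the $q_F(Y)$.

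Since $m_1$ and $m_2$ are odd, the disc around $p$ lifts to an annulus. Let $v\in H_1(\hat Y,\Z)$ be its core curve. At $w_y$ it is represented by the preimage of $\sigma$, and we orient it so that its period is $2iy$. In particular $v$ is non-separating. When $\delta$ turns once around $0$, the monodromy is a Dehn twist about each boundary curve of the annulus. It acts on homology by
\begin{equation}\label{eq:PL}
\alpha\mapsto\alpha\pm2(\alpha\cdot v)\,v.
\end{equation}
A class $\alpha\in v^\perp=\{\alpha:\alpha\cdot v=0\}$ has a representative outside the preimages of the discs. Thus $\int_\alpha\omega$ is a holomorphic function on all of $B$. In particular, we can define a holomorphic function on $B$ by
$$\ell=\frac12\int_v\omega.$$

The absolute period class of $\phi_\lambda$ has the form $P_0+\lambda\eta$, where $\eta$ is real, $P_0(v)=0$ and $\eta(v)=2$. Let $Z'\subset Z$ be the analytic subset defined by
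\begin{equation}\label{eq:Zprime}
F=F_0+c\,\ell,\qquad\int_\alpha\omega=P_0(\alpha)+\ell\,\eta(\alpha)\quad\text{for all }\alpha\in v^\perp.
\end{equation}
By \eqref{eq:contact}, it contains the points $w_y$.

Let $v^*$ be the cohomology class such that $\langle\theta,v^*\rangle=\theta(v)$ for all $\theta$, where $\langle\,,\rangle$ is the cup product. It spans the annihilator of $v^\perp$. So on $Z'\cap\Omega^*$ the period class of $\omega$ is
$$P=P_0+\ell\,\eta+t\,v^*,$$
where $t$ is a multivalued holomorphic function. We take the determination of $t$ that vanishes at the points $w_y$. By \eqref{eq:PL}, each turn of $\delta$ around $0$ changes $t$ by $\pm4\ell$, with a fixed sign. Hence
$$h=\Im(t/\ell)$$
is single-valued on $Z'\setminus\{\delta\ell=0\}$.

\begin{claim}
We have $h\leq0$ on $Z'\setminus\{\delta\ell=0\}$.
\end{claim}
\begin{proof}[Proof of the claim]
For $\lambda\in\C$, put $P_\lambda=P_0+\lambda\eta$. Since $\eta$ is real, $\langle\Re P_\lambda,\Im P_\lambda\rangle$ is a real-affine function of $\lambda$. For $\lambda\in\HH$ it is the area of the double cover of $\phi_\lambda$, namely $2\Im(F_0+c\lambda)$. So this formula holds for all $\lambda$. Using $\langle v^*,v^*\rangle=0$ and $P_\ell(v)=2\ell$, we get
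\begin{align*}
2\|q_F\|=\langle\Re P,\Im P\rangle
&=2\Im(F_0+c\,\ell)+2\Im t\,\Re\ell-2\Re t\,\Im\ell\\
&=2\Im F+2|\ell|^2h.
\end{align*}
The claim now follows from Lemma~\ref{lm:schwarz}.
\end{proof}

\subsection{End of the proof}
The germ of $Z'$ at $o$ has finitely many irreducible components. One of them contains a sequence $w_{y_k}$ with $y_k\to0$. Let $W$ be an irreducible representative of it, and put $W^*=W\setminus\{\delta\ell=0\}$. The regular locus of $W^*$ is connected and dense.

The function $h$ is nonpositive on $W^*$ and vanishes at $w_{y_k}$. A nonconstant holomorphic function on an irreducible germ is open. So $t/\ell$ is constant on a local branch of $W$ at $w_{y_k}$. By analytic continuation, $h$ vanishes identically on $W^*$.

Since $W$ is irreducible at $o$, there is a holomorphic map $\rho$ from the unit disc to $W$ that sends $0$ to $o$ and sends the punctured disc into $W^*$. The function $\delta\circ\rho$ vanishes at $0$ to some finite order $N\geq1$. On the punctured disc, the multivalued holomorphic function $(t/\ell)\circ\rho$ is real-valued, hence constant. But one turn around $0$ changes it by $\pm4N$. This contradiction proves Theorem~\ref{thm:odd}. \qed

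\section{Proof of Theorem~\ref{thm:sphere}}\label{sec:sphere}
In genus zero, the edges of a one-cylinder differential form two disjoint trees, one on the top and one on the bottom. A singularity of order $m$ is a vertex of valence $m+2$, so the leaves are the poles.

\begin{lemma}\label{lm:genus0}
Let $\M$ be an affine invariant submanifold of a stratum $\Q$ of genus zero. If all cylinders are free in $\M$, then $\M=\Q$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lm:onecyl}, $\M$ contains a one-cylinder differential. We fix a branch $V$ through it and deform within $V$. The twist is arbitrary. For an edge $f$, let $\partial_f$ be the vector that increases its length.

Choose a top edge $e$ and a bottom edge $e'$, each ending at a pole. Twist so that these poles lie on the same vertical. The vertical segment between them then bounds a vertical cylinder, which crosses only $e$ and $e'$. Widening this cylinder lengthens $e$ and $e'$ by the same amount. We do this until $e'$ is longer than the rest of the top tree (that is, the top tree without $e$), and $e$ is longer than the rest of the bottom tree.

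Let $f\neq e$ be a top edge. On the top circle, the two copies of $f$ are the two ends of an arc that avoids $e$. This arc is shorter than the two copies of $e'$ together. Twist so that its midpoint lies above the pole of $e'$, and take this vertical as the origin of the horizontal coordinate $x$. Both $f$ and $e'$ are then glued by $x\mapsto-x$, and the copies of $f$ lie above those of $e'$. So there is a vertical cylinder that crosses $f$ and $e'$ once each and meets no other edge. Hence $\partial_f+\partial_{e'}$ is tangent to $V$.

In the same way, $\partial_e+\partial_{f'}$ is tangent to $V$ for every bottom edge $f'$. Together with $\partial_e+\partial_{e'}$ and the twist, these vectors span all real deformations. Thus $\M$ has full dimension. Since strata of genus zero are connected, $\M=\Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
One implication is Kra's theorem. For the other, suppose that some $\phi\in\Rc$ has an unmarked zero $x_1$ of odd order, and let $\Q$ be its stratum. By Proposition~\ref{prop:free} and Lemma~\ref{lm:genus0}, $\Q\subset\Rc$. By Theorem~\ref{thm:odd}, it suffices to find an odd cylinder in $\Q$.

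Let $r$ be the number of singularities. Their orders add up to $-4$, so at least five are poles. Use two poles to form a bottom tree with a single edge. The valences of the other $r-2$ singularities add up to $2(r-3)$. So they can be arranged as a planar tree in which $x_1$ is joined to a pole by an edge $\sigma$. Take this as the top tree, and give the bottom edge the same total length.

Twist so that the pole of $\sigma$ lies above a bottom pole. Since $\sigma$ is shorter than the bottom edge, the vertical leaves through $\sigma$ form a cylinder. One of its boundary components is the saddle connection between the two poles, and the other is a single closed saddle connection at $x_1$. This cylinder is odd.
\end{proof}

\begin{corollary}\label{cor:hyp}
Let $g\geq2$ and $n=0$. The conjecture holds for every differential pulled back from the sphere by a map of degree two.
\end{corollary}
\begin{proof}
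Let $\phi=f^*\psi$ be retracting, with $\deg f=2$, and mark the branch values of $f$. Taking double covers gives a holomorphic map $\T_{0,2g+2}\to\T_{g,0}$ that carries $\tau^\psi$ to $\tau^\phi$. So $\psi$ is retracting, and its unmarked zeros have even order by Theorem~\ref{thm:sphere}. Over a branch value where $\psi$ has order $m$, the order of $\phi$ is $2m+2$. Hence all zeros of $\phi$ have even order.
\end{proof}

\section{Proof of Theorem~\ref{thm:closed}}\label{sec:closed}
In this section $n=0$, and $\Q$ is a stratum with a zero of odd order. It then has at least two such zeros.

\subsection{Reduction to components of strata}
\begin{lemma}\label{lm:reduction}
Suppose that all cylinders are free in $\M\subset\Q$, and that some $(X,\phi)\in\M$ is not pulled back from the sphere. Then $\M$ is a component of $\Q$.
\end{lemma}
\begin{proof}
Let $\hat\M$ be the locus of holonomy double covers of $\M$. As there are no poles, each cylinder lifts to a pair of twins. So $\hat\M$ is geminal, and Theorem~\ref{thm:AW} applies.

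If $\hat X$ were a torus cover, its involution would descend to the quotient of $\C$ by the lattice of absolute periods, and $\phi$ would be pulled back from the sphere. So $\hat X$ has a minimal half-translation quotient. This quotient is covered by $(X,\phi)$, hence has positive genus. Therefore $\hat X$ covers no half-translation sphere, which excludes case (c).

In cases (a) and (b), the surfaces of $\hat\M$ are covers of degree at most two of the members of a component $\Cc'$ of a stratum. By the previous paragraph, $\Cc'$ has positive genus, is not hyperelliptic, and does not consist of torus covers. Take $X'\in\M$ with dense orbit. Its double cover $\hat X'$ covers a surface $Y'$ with dense orbit in $\Cc'$. By Section~\ref{sec:geminal}, $Y'$ is the minimal quotient of $\hat X'$. So the map $\hat X'\to Y'$, of degree at most two, factors through the double cover $\hat X'\to X'$. Thus $X'=Y'$, and $\M$ is a component of $\Q$.
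\end{proof}

\subsection{Odd cylinders in non-hyperelliptic components}
\begin{proposition}\label{prop:component}
Let $g\geq3$. Every non-hyperelliptic component $\Cc$ of $\Q$ contains a differential with an odd cylinder.
\end{proposition}
\begin{proof}\hfill

\noindent\underline{\textbf{Step 1.}}
Let $\Cc_0$ be given by Theorem~\ref{thm:Lanneau}. By Lemma~\ref{lm:onecyl}, it contains a one-cylinder differential $\phi_0$. Since $\phi_0$ is not a square, it has both top and bottom edges.

Its graph of edges has a single vertex, of valence $4g-2$. Replace this vertex by a small planar tree whose vertices have valences $m_j+2$, where the $m_j$ are the orders prescribed by $\Q$. We choose the tree so that one of its edges $\sigma$ joins two vertices $x_1,x_2$ of odd order. Slightly adjust the length of one old edge so that the two circles have equal length. This gives a one-cylinder differential in $\Q$, which tends to $\phi_0$ as the new edges shrink. So it lies in $\Cc$. By connectedness, it stays in $\Cc$ for all admissible lengths and twists.

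If $\sigma$ is a mixed edge, twist so that its two copies are vertically aligned. The vertical leaves through $\sigma$ then form an odd cylinder. By symmetry, we may now assume that $\sigma$ is a top edge. There are also a top edge $e\neq\sigma$ and a bottom edge $e'$, inherited from $\phi_0$.

\medskip
\noindent\underline{\textbf{Step 2.}}
The two copies of $\sigma$ leave two gaps $G_1,G_2$ on the top circle, and the two copies of $e'$ leave two gaps $H_1,H_2$ on the bottom circle. No gap is empty, because there are no poles. We choose the lengths and the labels so that
\begin{equation}\label{eq:gaps}
|H_1|<|G_1|,\qquad|H_2|<|G_2|.
\end{equation}
Give $e$ a large length $R$. The length of $e'$ will be determined by the equality of the two circles, and will be $R+O(\sqrt R)$.

If $e$ has a copy in each top gap, give all other edges length $1$. Then \eqref{eq:gaps} holds for large $R$. Otherwise both copies of $e$ lie in one gap, say $G_2$. Choose an edge $f$ with a copy in $G_1$, give it length $\sqrt R$, and give all remaining edges length $1$. At most one copy of $f$ lies on the bottom circle, so we can take for $H_1$ a gap containing no copy of $f$. Then $|H_1|=O(1)$ and $|H_2|=O(\sqrt R)$, while $|G_1|\geq\sqrt R$ and $|G_2|\geq2R$. Again \eqref{eq:gaps} holds.

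\medskip
\noindent\underline{\textbf{Step 3.}}
Twist so that the midpoint of $G_1$ lies above that of $H_1$, and take this vertical as the origin of $x$. The midpoint of $G_2$ then lies above that of $H_2$, and both $\sigma$ and $e'$ are glued by $x\mapsto-x$. By \eqref{eq:gaps}, each closed copy of $\sigma$ lies above the interior of a copy of $e'$. So the vertical leaves through $\sigma$ form a cylinder. Its boundary components are single closed saddle connections, one at $x_1$ and one at $x_2$. This cylinder is odd.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{thm:closed}]
In genus two, every holomorphic quadratic differential is pulled back by the hyperelliptic map, so Corollary~\ref{cor:hyp} gives both statements. Assume $g\geq3$, and let $\M$ be a piece of $\Rc$ in $\Q$.

By Corollary~\ref{cor:hyp}, $\M$ is not a hyperelliptic component. By Proposition~\ref{prop:component} and Theorem~\ref{thm:odd}, it is not a non-hyperelliptic component either. So $\M$ has positive codimension, which proves (ii).

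By Proposition~\ref{prop:free} and Lemma~\ref{lm:reduction}, every differential in $\M$ is therefore pulled back from the sphere. The degree of the map is at least three, by Corollary~\ref{cor:hyp}. Together with Kra's theorem, this proves (i).
\end{proof}

\end{document}
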